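\documentclass[aps,prl,onecolumn,amssymb,amsmath,10pt]{revtex4}

\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cD}{{\cal D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rigorous Derivation of the Hammer--Son Law for Two-Dimensional Boson Droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bosons in the plane with an attractive contact interaction form self-bound droplets. Hammer and Son predicted that each particle added to a large droplet multiplies its binding energy by the universal factor $8.567\ldots$ We prove this prediction for the many-body Schr\"odinger operator with point interactions. The proof separates the logarithmic pair singularity from the wave function and controls the remaining collisions by the second moment of the kinetic energy.
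\end{abstract}

\maketitle

Cold atoms that are confined to a plane and tuned to a weak attraction have been observed to form Townes solitons \cite{CH,BH}. In mean field theory, with $\hbar=1$ and mass $1/2$, the energy of $N$ bosons in a normalized orbital $u$ is
\begin{equation}\label{mf}
N\int|\nabla u|^2-\frac{gN^2}{2}\int|u|^4 ,
\end{equation}
where $g$ is the strength of the attraction. The two terms scale in the same way, and their competition is decided by the sharp Gagliardo--Nirenberg inequality \cite{W},
\begin{equation}\label{GN}
\int|u|^4\le\theta\int|u|^2\int|\nabla u|^2,\qquad \theta=\frac{2}{\|Q\|_2^2},\qquad u\in H^1(\bR^2).
\end{equation}
Equality holds for the Townes profile $Q$, the positive radial decaying solution of $-\Delta Q+Q=Q^3$. It is a Schwartz function with $\|\nabla Q\|_2^2=\|Q\|_2^2=11.70\ldots$ Thus \eqref{mf} has a minimizer only if $gN=\|Q\|_2^2$, and this minimizer has zero energy and arbitrary size.

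Pair correlations remove the degeneracy. A contact attraction binds two particles with some energy $B_2$, and their wave function has a logarithmic singularity. As a result, the coupling felt at a short length $\ell$ is $g\simeq8\pi/\log(1/\ell^2B_2)$. Hammer and Son \cite{HS} inserted this running coupling into \eqref{mf} and concluded that the binding energy $B_N$ of $N$ bosons satisfies
\begin{equation}\label{law}
\lim_{N\to\infty}\frac{B_{N+1}}{B_N}=e^{\kappa}=8.567\ldots,\qquad \kappa=\frac{8\pi}{\|Q\|_2^2}=4\pi\theta .
\end{equation}
Exponential growth of $B_N$ had been anticipated by Rajeev \cite{Ra}. The ratio is $16.52$ for $N=2$ \cite{BT,HS}, and computations with up to $26$ particles support \eqref{law} \cite{BP}.

This argument assumes that the droplet has only two features, an independent singularity for each pair and a smooth orbital. Between the sizes of the dimer and of the droplet, however, there are of order $N$ dyadic scales, and clusters could form on any of them. Moreover, $B_N$ is smaller by a factor $N$ than either term in \eqref{mf}. In this letter we derive \eqref{law} from the many-body Hamiltonian.

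The Hamiltonian was constructed by Dell'Antonio, Figari and Teta \cite{DFT}; see also \cite{DR}. It is the norm resolvent limit of Schr\"odinger operators with shrinking potential wells \cite{GQT,GH}. These constructions estimate the interactions between different pairs one at a time, which gives $\log(B_N/B_2)\le CN^2$. The same operator governs the moments of the critical stochastic heat flow \cite{GQT,CSZ}. Ganguly and Nam \cite{GaN} proved that the $N$-th moment of this flow is at least $\exp(e^{cN})$, in agreement with Rajeev's prediction. In another line of work, the functional \eqref{mf} has been derived for attractive potentials whose range shrinks less than exponentially fast in $N$ \cite{LNR,NR,JV}; see \cite{Re} for the dynamics. In that regime the coupling does not run. We know of no earlier proof of \eqref{law}, or of the weaker statement $B_N^{1/N}\to e^\kappa$.

Our high-momentum estimate uses an idea from the derivation of the Gross--Pitaevskii equation by Erd\H os, Schlein and Yau \cite{ESY}. Once the explicit two-body profile is taken out of the wave function, a second moment of the energy controls one derivative in each of two particle variables, and this suffices to handle collisions. Second moments were applied to attractive planar gases in \cite{LNR}. Here the profile is taken out by passing to the coefficient of the logarithmic singularity. What remains is built from the free heat semigroup, which supplies the second moment of the kinetic energy at every scale. We use it to show that collisions at momenta far above the root mean square momentum are negligible, whatever the size of the state.

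\smallskip

We turn to the precise formulation. Let $\cH_n$ be the space of symmetric functions in $L^2(\bR^{2n})$, let $a^*,a$ be the bosonic creation and annihilation operators, and let $T=\sum_jp_j^2$ with $p_j=-i\nabla_j$. Throughout, $n=N-2$. A colliding pair at $z\in\bR^2$ together with $n$ spectators is described by a vector in $\cK_n=L^2(\bR^2;\cH_n)$. On this space $T,a,a^*$ act on the spectators, and $P=-i\nabla_z$. The restriction to the collision set,
\[
(J\Psi)(z)=2^{-1/2}a(z)^2\Psi ,
\]
is bounded from $\cH_N\cap H^2$ to $\cK_n$. Formally, the Hamiltonian is $T-gJ^*J$ with an infinitesimal $g$.

Let $h_t$ be the kernel of $e^{t\Delta}$ on $\bR^2$, and put $a_t(z)=a(h_t(\cdot-z))$. We have $a(f)e^{-tT}=e^{-tT}a(e^{t\Delta}f)$ and $h_t^2=h_{t/2}/8\pi t$. Normal ordering therefore gives
\begin{equation}\label{Rt}
R_t:=Je^{-tT}J^*=\frac{e^{-t(P^2/2+T)}}{8\pi t}+O_t,\qquad O_t=O_t'+O_t'',
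\end{equation}
with the operator valued kernels
\[
O_t'(z,z')=2h_t(z-z')\,a_t^*(z')e^{-tT}a_t(z),\qquad
O_t''(z,z')=\tfrac12\,a_t^*(z')^2e^{-tT}a_t(z)^2 .
\]
Note that $R_t\ge0$. For $\lambda>0$ we set $G_\lambda=(T+\lambda)^{-1}$ and
\begin{equation}\label{L}
\cL_\lambda=\int_0^\infty\Big(8\pi e^{-\lambda t}R_t-\frac{e^{-t}}{t}\Big)\rd t
=8\pi\int_0^\infty e^{-\lambda t}O_t\,\rd t-\log(\lambda+P^2/2+T).
\end{equation}
The last integral is a bounded operator, see \eqref{rough} below. Hence $\cL_\lambda$ is self-adjoint and has the same form domain $\cD$ as the logarithm.

The point interaction Hamiltonian $H_N$ of \cite{DFT}, restricted to bosons, is defined as follows. Its quadratic form acts on $\Psi=\phi+G_\lambda J^*\xi$, with $\phi\in\cH_N\cap H^1$ and $\xi\in\cD$, by
\begin{equation}\label{form}
\la\Psi,(H_N+\lambda)\Psi\ra=\la\phi,(T+\lambda)\phi\ra-\frac1{8\pi}\la\xi,(\cL_\lambda+\log B_2)\xi\ra .
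\end{equation}
The decomposition of $\Psi$ is unique, and the resulting form of $H_N$ is closed and does not depend on $\lambda$ \cite{DFT}. The term $G_\lambda J^*\xi$ contains the logarithmic pair profile, and $\xi$ is called the charge. We set $B_N=-\inf{\rm spec}\,H_N$. The letters $c,C$ denote positive constants that do not depend on $N$.

\smallskip

{\bf Theorem 1.} {\it For all $B_2>0$ and $N\ge3$,
\begin{equation}\label{growth}
-\log N-C\le\log\frac{B_N}{B_2}-\kappa N\le C\sqrt N\,(\log N)^2
\end{equation}
and
\begin{equation}\label{ratio}
\Big|\frac{B_{N+1}}{B_N}-e^\kappa\Big|\le CN^{-1/4}\log N .
\end{equation}}

The theorem applies to genuine potential wells if their range tends to zero before $N\to\infty$, by \cite{GQT,GH}. It also bounds the moments of the stochastic heat flow. When tested against $\ph\in L^2(\bR^2)$ at both ends, the $N$-th moment equals $\la\ph^{\otimes N},e^{-tH_N/2}\ph^{\otimes N}\ra$, with $B_2$ fixed by the parameter of the flow \cite{GQT,CSZ}. It is therefore at most $\|\ph\|^{2N}\exp(te^{\kappa N+o(N)})$, which has the doubly exponential form of the lower bound in \cite{GaN}.

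\smallskip

{\it Outline of the proof.} By \eqref{form}, $H_N\ge-\lambda$ if and only if $\cL_\lambda\le-\log B_2$; for the forward implication take $\phi=0$. A dilation shows that $\cL_\lambda$ is unitarily equivalent to $\cL-\log\lambda$, where $\cL=\cL_1$. Consequently
\begin{equation}\label{Ln}
\log\frac{B_N}{B_2}=L_n:=\sup{\rm spec}\,\cL\big|_{\cK_n}.
\end{equation}
In part (i) we determine $L_n$ up to an error $\sqrt n(\log n)^2$. The main contribution comes from $O_t''$, which dissolves the colliding pair and forms a new pair out of two spectators. This error is far too large to compare $L_{n+1}$ with $L_n$ directly. In part (ii) we show that the increments $L_{n+1}-L_n$ can decrease only slowly, because $\cL$ has an approximate top eigenvector with a macroscopically occupied orbital. A Tauberian argument then gives \eqref{ratio}. It suffices to consider large $n$. We write $\la A\ra_\xi=\la\xi,A\xi\ra$.

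\smallskip

{\it (i) Exponential growth of the binding energy.} For a symmetric function $\sigma(k,q)$ on $\bR^2\times\bR^2$ with $|\sigma|\le1$ and for $\psi\in\cH_n$, define
\[
(X_\sigma\psi)(w,x_3,\dots,x_n)=\sqrt{n(n-1)}\,\big[\sigma(p_1,p_2)\psi\big](w,w,x_3,\dots,x_n).
\]
Let $\cN_{>\Lambda}$ and $T_{>\Lambda}$ be the number and the kinetic energy of the particles with $|p_j|>\Lambda$, and let $T_{\le\Lambda}=T-T_{>\Lambda}$. The next theorem bounds collisions at high, intermediate and low momenta. Part (a) is the second moment estimate.

\smallskip

{\bf Theorem 2.} {\it Let $n\ge2$, $t>0$, $M\ge1$ and $\Lambda_0\ge0$. Put $\Lambda^2=M/(nt)$ and $k_*=\max(|k|,|q|)$. The following inequalities hold on $\cH_n$, with an absolute constant $C$.

(a) If $\sigma$ vanishes for $k_*\le\Lambda$, then
\[
X_\sigma^*X_\sigma\le Cn\,\frac{\log(1+M)}{M}\;T_{>\Lambda}\,(1+tT).
\]

(b) If $\sigma$ vanishes unless $\Lambda_0<k_*\le\Lambda$, then
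\[
X_\sigma^*X_\sigma\le C\,\big(Mn\,\cN_{>\Lambda_0}T/t\big)^{1/2}.
\]

(c) If $\sigma=m(k)m(q)$, where $m$ is radial, $0\le m\le1$ and $m(k)=0$ for $|k|>\Lambda$, then
\[
X_\sigma^*X_\sigma\le\theta n\,T_{\le\Lambda}+n\Lambda^2/\pi .
\]}

{\it Proof of Theorem 2.} In Fourier space, restriction to $x_1=x_2$ is an integral over $q$ at fixed $K=k+q$. By symmetry it is twice the integral over $|q|\le|k|$. Let $v\ge0$ be a weight that is positive where $\sigma\neq0$ and $|q|\le|k|$. The Schwarz inequality and the symmetry of $\psi$ give
\begin{equation}\label{schwarz}
\|X_\sigma\psi\|^2\le\frac1{\pi^2}\Big(\sup_K\int_{|q|\le|K-q|}\frac{|\sigma(K-q,q)|^2}{v(K-q,q)}\,\rd q\Big)\Big\la\sum_{i\ne j}v(p_i,p_j)\Big\ra_\psi .
\end{equation}
For (a) take $v={\bf 1}(|k|>\Lambda)\,k^2(q^2+\mu)$ with $\mu=1/(nt)$. The integral is at most
\[
\int\frac{\rd q}{\max(\Lambda^2,q^2)\,(q^2+\mu)}\le\frac{\pi}{\Lambda^2}\big(1+\log(1+M)\big).
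\]
The mixed derivatives are bounded by a second moment, $\sum_{i\ne j}v(p_i,p_j)\le T_{>\Lambda}(T+n\mu)$. Since $(T+n\mu)/\Lambda^2=n(1+tT)/M$, this proves (a).

For (b) take $v={\bf 1}(|k|>\Lambda_0)|k|$. The integral is at most $\int_{|q|\le\Lambda}|q|^{-1}\rd q=2\pi\Lambda$, and $\sum_{i\ne j}v(p_i,p_j)\le n(\cN_{>\Lambda_0}T)^{1/2}$.

For (c) we use a device of L\'evy-Leblond \cite{LL}, in the form given by Lewin \cite{Le}. First let $\psi\in\cH_r$, $2\le r\le n$, be normalized, with all momenta in $|p|\le\Lambda$. The momentum transfer between two such particles is at most $2\Lambda$. Thus
\[
I:=\|\psi|_{x_1=x_2}\|^2=\la W(x_1-x_2)\ra_\psi,\qquad W(x)=\int_{|k|\le2\Lambda}e^{ikx}\frac{\rd k}{(2\pi)^2}.
\]
Fix $x_2,\dots,x_r$. Let $\nu$ be their empirical probability measure, and let $u$ be the normalization of $\psi(\cdot,x_2,\dots,x_r)$. Convolution with $W$ is an orthogonal projection, so \eqref{GN} gives
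\[
2\la|u|^2,W*\nu\ra-\la\nu,W*\nu\ra\le\la|u|^2,W*|u|^2\ra\le\int|u|^4\le\theta\|\nabla u\|^2 .
\]
Averaging over $x_2,\dots,x_r$ with the marginal of $|\psi|^2$, we obtain
\[
2I-\frac{(r-2)I+W(0)}{r-1}\le\frac{\theta}{r}\la T\ra_\psi .
\]
As $W(0)=\Lambda^2/\pi$, it follows that
\begin{equation}\label{band}
r(r-1)I\le\theta n\la T\ra_\psi+n\Lambda^2/\pi .
\end{equation}
This is trivially true for $r=0,1$ as well.

Now second quantize the isometry $u\mapsto mu\oplus\sqrt{1-m^2}\,u$. This gives an isometry $V$ from $\cH_n$ into a product of two Fock spaces, with $(a(f)\otimes1)V=Va(m(p)f)$. On the range of $V$ the first factor contains at most $n$ particles, all with $|p|\le\Lambda$. We apply \eqref{band} to this factor. Since $V^*(T\otimes1)V=\sum_jm(p_j)^2p_j^2\le T_{\le\Lambda}$, we get (c). \hfill$\Box$

\smallskip

{\it Proof of \eqref{growth}.} Theorem 2 extends to $\cK_n$ by integration over $z$. Put
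\[
\sigma_t=e^{-t(k^2+q^2)/2},\qquad Y_t=X_{\sigma_t}e^{-tT/2},
\]
so that $(Y_t\xi)(z,w)=e^{-tT/2}a_t(w)^2\xi(z)$. The Schwarz inequality in $(z,z')$ gives
\begin{equation}\label{four}
\pm O_t''\le\tfrac12Y_t^*Y_t .
\end{equation}
(Moser and Seiringer \cite{MS} treat the corresponding term for four fermions in three dimensions in a similar way.) Likewise,
\[
|\la O_t'\ra_\xi|\le2\iint h_t(z-w)\,\|a_{t/2}(w)e^{-tT/2}\xi(z)\|^2\,\rd w\,\rd z .
\]
We use $a^*(f)a(f)\le\||p|^{-1/2}f\|^2\sum_j|p_j|$, together with $\sum_j|p_j|\le\sqrt{nT}$ and $\||p|^{-1/2}h_{t/2}\|^2=(16\pi t)^{-1/2}$. This yields
\begin{equation}\label{three}
\pm O_t'\le\Big(\frac{nT}{4\pi t}\Big)^{1/2}e^{-tT},\qquad \int_0^\infty|\la O_t'\ra_\xi|\,\rd t\le\frac{\sqrt n}{2}\|\xi\|^2 .
\end{equation}
Parts (a) and (b) of Theorem 2, with $M=1$ and $\Lambda_0=0$, now give the rough bounds
\begin{equation}\label{rough}
Y_t^*Y_t\le Cn\,T\omega(tT),\qquad \pm O_t\le Cn\,T\omega(tT),\qquad \omega(s)=(1+s+s^{-1/2})e^{-s}.
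\end{equation}
In particular, $\cO:=8\pi\int_0^\infty e^{-t}O_t\,\rd t$ has norm at most $Cn$, and the first integral in \eqref{L} converges absolutely as a form on $\cD$.

To find the sharp constant, let $\|\xi\|=1$ and $\xi_t={\bf 1}(n^{-4}\le tT\le4\log n)\xi$. By \eqref{rough} and the spectral theorem,
\begin{equation}\label{outside}
\int_0^\infty\|Y_t(\xi-\xi_t)\|^2\rd t\le Cn\Big(\int_0^{n^{-4}}+\int_{4\log n}^\infty\Big)\omega(s)\,\rd s\le\frac Cn .
\end{equation}
Put $\psi_t=e^{-tT/2}\xi_t$, choose $M=\sqrt n$, and split $\sigma_t$ at $k_*=\Lambda$. Parts (c) and (a) of Theorem 2 give
\[
\|Y_t\xi_t\|\le\sqrt{\theta n}\,\Big\la T_{\le\Lambda}+\frac{\Lambda^2}{\pi\theta}\Big\ra_{\psi_t}^{1/2}+Cn^{1/4}(\log n)\,\la T_{>\Lambda}\ra_{\psi_t}^{1/2}.
\]
The two terms use complementary parts of the kinetic energy. Hence, by the Schwarz inequality,
\[
\|Y_t\xi_t\|^2\le\big(\theta n+C\sqrt n(\log n)^2\big)\Big\la T+\frac{1}{\pi\theta\sqrt n\,t}\Big\ra_{\psi_t}.
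\]
We have $\int\la T\ra_{\psi_t}\rd t\le1$ and $\int\|\psi_t\|^2\,\rd t/t\le C\log n$. With \eqref{outside} and the triangle inequality, this shows that
\[
\int_0^\infty\|Y_t\xi\|^2\rd t\le\theta n+C\sqrt n(\log n)^2 .
\]
The logarithm in \eqref{L} is nonnegative for $\lambda=1$. Thus \eqref{four} and \eqref{three} imply $L_n\le4\pi\theta n+C\sqrt n(\log n)^2$.

For the lower bound let $u=Q/\|Q\|_2$, so that $\|\nabla u\|=1$ and $\int u^4=\theta$. Take the unit vector $\xi(z)=\theta^{-1/2}u(z)^2\,u^{\otimes n}$. Then $\la O_t'\ra_\xi\ge0$, because all kernels are positive. With $u_t=e^{t\Delta}u$,
\[
\la O_t''\ra_\xi=\frac{n(n-1)}{2\theta}\Big(\int u^2u_t^2\Big)^2\la u,u_t\ra^{n-2}\ge\frac{\theta n(n-1)}{2}(1-Ct)\,e^{-(n-2)t}.
\]
Here we used $\|u_t-u\|\le Ct$ and Jensen's inequality $\la u,u_t\ra\ge e^{-t}$. Jensen's inequality also gives $\la\log(1+P^2/2+T)\ra_\xi\le\log(n+C)$. Therefore $L_n\ge4\pi\theta n-\log n-C$. By \eqref{Ln}, this proves \eqref{growth}. \hfill$\Box$

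\smallskip

{\it (ii) Convergence of the ratios.} The errors in this part are measured by the operator
\begin{equation}\label{Z}
Z=-\partial_\lambda\cL_\lambda\big|_{\lambda=1}=8\pi\int_0^\infty te^{-t}R_t\,\rd t=8\pi JG_1^2J^* .
\end{equation}
By \eqref{Rt} and \eqref{rough}, $Z\le Cn\,T^{-1}$. We first show that $Z$ is of order one near the top of the spectrum. Let $\|\xi\|=1$ and $\la\cL\ra_\xi\ge L_n-1/10$. The function $\lambda\mapsto\la\cL_\lambda\ra_\xi$ is convex, and it is bounded by $L_n-\log\lambda$. Hence $(\lambda-1)\la Z\ra_\xi\ge\log\lambda-1/10$. Choosing $\lambda=2$ and $\lambda=1/2$, we find the virial bound
\begin{equation}\label{virial}
1/2\le\la Z\ra_\xi\le2 .
\end{equation}

The next theorem contains two double commutator estimates. The first is a version of the IMS localization formula. The second has the form that is used to relate condensation to the absence of a charge gap \cite{Wa,TW}. A symmetric function $\chi$ on $\bR^{2N}$ acts on $\cK_n$ as multiplication by $\chi(z,z,x_1,\dots,x_n)$, so that $J^*\chi=\chi J^*$.

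\smallskip

{\bf Theorem 3.} {\it Let $\xi\in\cD\subset\cK_n$.

(a) Let $\chi_\alpha$ be real symmetric functions on $\bR^{2N}$, indexed by a measure space, and write $\sum_\alpha$ for the integral over $\alpha$. Suppose that $\sum_\alpha\chi_\alpha^2=1$ and $\sum_\alpha|\nabla\chi_\alpha|^2\le\eta$, and that $X\mapsto(\chi_\alpha(X))_\alpha$ is a $C^2$ map into $L^2(\rd\alpha)$ with bounded second derivatives. Then
\[
\sum_\alpha\la\cL\ra_{\chi_\alpha\xi}\ge\la\cL\ra_\xi-\eta\la Z\ra_\xi .
\]

(b) Let $f$ be a real Schwartz function with $\|f\|=1$, and let $a=a(f)$. Then
\[
\la\cL\ra_{a^*\xi}+\la\cL\ra_{a\xi}\ge{\rm Re}\,\la(2a^*a+1)\xi,\cL\xi\ra-\|\nabla f\|^2\la Z\ra_\xi .
\]}

{\it Proof of Theorem 3.} (a) In this proof $C_N$ may depend on $N$ and on the functions $\chi_\alpha$. The operator $E_t=e^{-tT}-\sum_\alpha\chi_\alpha e^{-tT}\chi_\alpha$ has the kernel
\[
0\le\tfrac12\sum_\alpha|\chi_\alpha(X)-\chi_\alpha(X')|^2e^{-tT}(X,X')\le C_N\,t\,e^{-2tT}(X,X').
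\]
By \eqref{L}, for $\mu\ge1$,
\[
\Delta_\mu:=\la\cL_\mu\ra_\xi-\sum_\alpha\la\cL_\mu\ra_{\chi_\alpha\xi}=8\pi\int_0^\infty e^{-\mu t}\la J^*\xi,E_tJ^*\xi\ra\,\rd t .
\]
The integral converges absolutely and is bounded by $C_N\|G_{\mu/2}J^*|\xi|\,\|^2$. This shows that $\chi_\alpha\xi\in\cD$ for almost every $\alpha$, and that $\Delta_\mu\to0$ as $\mu\to\infty$.

Let $S_\alpha=[T,\chi_\alpha]=-S_\alpha^*$. Then $[\chi_\alpha,G_\mu]=G_\mu S_\alpha G_\mu$ and $[\chi_\alpha,S_\alpha]=2|\nabla\chi_\alpha|^2$. Therefore
\[
G_\mu-\sum_\alpha\chi_\alpha G_\mu\chi_\alpha=\tfrac12\sum_\alpha[\chi_\alpha,[\chi_\alpha,G_\mu]]=G_\mu\Theta_\mu G_\mu,\qquad
\Theta_\mu=\sum_\alpha\big(|\nabla\chi_\alpha|^2-S_\alpha^*G_\mu S_\alpha\big).
\]
Since $S_\alpha$ is of first order, $-C_N\le\Theta_\mu\le\eta$ for all $\mu\ge1$. Subtract this identity from the same identity with $\mu=1$. As $G_1-G_\mu=(\mu-1)G_1G_\mu$, both sides of the difference extend by continuity to forms on $H^{-2}$, a space that contains $J^*\xi$. Thus
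\[
\Delta_1-\Delta_\mu=8\pi\la\Theta_1\ra_{G_1J^*\xi}-8\pi\la\Theta_\mu\ra_{G_\mu J^*\xi}.
\]
The last term vanishes as $\mu\to\infty$, and we obtain $\Delta_1\le\eta\la Z\ra_\xi$.

(b) The operators $a$ and $a^*$ preserve the form domains, because $\log(1+A+p^2)\le\log(1+A)+\log(1+p^2)$ for $A\ge0$. Put $b=a(f-e^{t\Delta}f)$ and $(D\Psi)(z)=\sqrt2f(z)a(z)\Psi$. Then
\[
[J,a]=[D,a]=0,\qquad[J,a^*]=D,\qquad[e^{-tT},a^*]=-b^*e^{-tT}.
\]
Using these relations and their adjoints, we find $[R_t,a^*]=(D-Jb^*)e^{-tT}J^*$ and
\[
[a,[R_t,a^*]]=-\la f,(1-e^{t\Delta})f\ra R_t+(D-Jb^*)e^{-tT}(D-Jb^*)^*\ge-t\|\nabla f\|^2R_t .
\]
All products are well defined, since $f$ is a Schwartz function and $e^{-tT}$ is smoothing. Finally,
\[
aR_ta^*+a^*R_ta=aa^*R_t+R_ta^*a+[a,[R_t,a^*]] .
\]
The same identity holds for the constant $e^{-t}/t$ in \eqref{L}, with vanishing commutator. Integration over $t$ gives (b). \hfill$\Box$

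\smallskip

Part (b) is useful if the orbital $f$ is macroscopically occupied. We do not need complete condensation for this, nor the existence of a ground state.

\smallskip

{\bf Theorem 4.} {\it For all large $n$ there are a real Schwartz function $f$ and a unit vector $\xi\in\cK_n$ in the domain of $\cL$ such that
\[
\|f\|=1,\qquad\|\nabla f\|\le C,\qquad\|a(f)\xi\|^2\ge cn,\qquad\|(\cL-L_n)\xi\|\le C/n .
\]}

{\it Proof of Theorem 4. Step 1: few particles have high momentum.} Let $\delta>0$ be an absolute constant, to be fixed in Step 2. By $Z\le Cn\,T^{-1}$ we can choose $\Lambda_0$, depending only on $\delta$, such that $\la Z\ra\le1/4$ for every unit vector on which $T\ge\delta n\Lambda_0^2$. We localize the number $\cN=\cN_{>\Lambda_0}$, in the manner of \cite{LS}.

The logarithm in \eqref{L} commutes with $\cN$. Moreover $\cO=\sum_{|d|\le2}\cO_d$, where $\cO_d$ raises $\cN$ by $d$. Each $\cO_d$ is a Fourier coefficient of $s\mapsto e^{is\cN}\cO e^{-is\cN}$, so $\|\cO_d\|\le Cn$. Take smooth real functions with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_1=0$ on $[2\delta n,\infty)$, $\zeta_2=0$ on $(-\infty,\delta n]$, and $|\zeta_j'|\le C/(\delta n)$. Then
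\[
\cL-\sum_j\zeta_j(\cN)\cL\,\zeta_j(\cN)=\tfrac12\sum_d\cO_d\sum_j\big(\zeta_j(\cN+d)-\zeta_j(\cN)\big)^2 ,
\]
and the right side has norm at most $C/(\delta^2n)$.

Start from a unit vector $\xi_0$ with $\la L_n-\cL\ra_{\xi_0}\le1/n$. One of the two vectors $\zeta_j(\cN)\xi_0$ has squared norm at least $1/2$; call its normalization $\xi$. Since $L_n-\cL\ge0$,
\begin{equation}\label{near}
\la L_n-\cL\ra_\xi\le C/(\delta^2n).
\end{equation}
If $j=2$, then $T\ge\delta n\Lambda_0^2$ on $\xi$, which contradicts \eqref{virial} for large $n$. Hence $j=1$, and $\cN\le2\delta n$ on $\xi$.

{\it Step 2: concentration in phase space.} Since $\kappa>2$, \eqref{growth} and \eqref{near} give $\la\cO\ra_\xi\ge2n$ for large $n$. The times $t>4/n$ contribute at most $(n/4)\la Z\ra_\xi\le n/2$ to $\la\cO\ra_\xi$, because $O_t\le R_t$ and $R_t\ge0$. The term $O_t'$ contributes at most $4\pi\sqrt n\le n/2$. By \eqref{four},
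\[
\int_0^{4/n}\|X_{\sigma_t}e^{-tT/2}\xi\|^2\,\rd t\ge\frac{n}{4\pi}.
\]
Fix a radial $m\in C_c^\infty(\bR^2)$ with $0\le m\le1$ and $m(k)=1$ for $|k|\le\Lambda_0$. Split the symbol $\sigma_t\,(1-m(k)m(q))$ at $k_*^2=M/(nt)$. By Theorem 2(a) and (b), the integrals of $\|X_\sigma e^{-tT/2}\xi\|^2$ for the two pieces are at most
\[
Cn\,\frac{\log(1+M)}{M}\qquad\text{and}\qquad Cn\sqrt{M\delta},
\]
with absolute constants. We fix first $M$ and then $\delta$ so that both are at most $n/1000$. By the triangle inequality, the integral for the remaining symbol $\sigma_t\,m(k)m(q)$ is at least $n/25$. Hence for some $t\le4/n$ the function $f=m(p)h_t$ and its translates $f_w=f(\cdot-w)$ satisfy
\begin{equation}\label{conc}
\int\|a(f_w)^2\xi\|^2\,\rd w\ge\int\|e^{-tT/2}a(f_w)^2\xi\|^2\,\rd w\ge cn^2 .
\end{equation}
The functions $m(p)h_t$, $0<t\le1$, are real, bounded in Schwartz space, and bounded away from zero in $L^2$. We may therefore normalize $f$, changing only $c$, and we have $\|\nabla f\|\le C$ and $|f|\le C\ph$, where $\ph(x)=(1+x^2)^{-2}$.

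{\it Step 3: fixing the position.} Write $\ph_w=\ph(\cdot-w)$, and define on $\bR^{2N}$
\[
\chi_w=\frac1{3N}\sum_{j=1}^N\ph_w(x_j)\quad(w\in\bR^2),\qquad\chi_*=\Big(1-\int\chi_w^2\,\rd w\Big)^{1/2}.
\]
Since $\ph\le1$ and $\int\ph=\pi$, we have $\int\chi_w^2\,\rd w\le\pi/9<1/2$. The Schwarz inequality then gives
\[
|\nabla\chi_*|^2\le\int|\nabla\chi_w|^2\,\rd w=\frac{\|\nabla\ph\|^2}{9N}.
\]
Theorem 3(a), \eqref{virial} and \eqref{near} imply
\begin{equation}\label{loc1}
\int\la L_n-\cL\ra_{\chi_w\xi}\,\rd w\le C_1/n .
\end{equation}

Let $\pi_w=|f_w\ra\la f_w|$, and let a superscript indicate the spectator on which an operator acts. We have $\pi_w\le\|f\|_1|f_w|\le C\ph_w$. Dropping the nonnegative contribution of the colliding pair to $\chi_w$, we get
\[
3N\,{\rm Re}\,\la a(f_w)\xi,a(f_w)\chi_w\xi\ra\ge\sum_{i\ne j}\la\pi_w^{(i)}\ph_w^{(j)}\ra_\xi-\sum_i\|\pi_w^{(i)}\xi\|\,\|\ph_w^{(i)}\xi\| .
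\]
The first sum is at least $c\|a(f_w)^2\xi\|^2$. The integral of the second sum over $w$ is at most $Cn$. By \eqref{conc}, therefore,
\[
\int{\rm Re}\,\la a(f_w)\xi,a(f_w)\chi_w\xi\ra\,\rd w\ge cn .
\]
Since $\int\|a(f_w)\xi\|^2\rd w\le Cn$, the Schwarz inequality gives, for some $c_1>0$,
\begin{equation}\label{loc2}
\int\|a(f_w)\chi_w\xi\|^2\,\rd w\ge2c_1n .
\end{equation}

{\it Step 4: an approximate eigenvector.} Put $\hat n_w=a^*(f_w)a(f_w)$ and $\eps=2C_1/(c_1n^2)$. From \eqref{loc1}, \eqref{loc2} and $\int\|\chi_w\xi\|^2\rd w\le1$,
\[
\int\la\cL+\eps\hat n_w-L_n-\eps c_1n\ra_{\chi_w\xi}\,\rd w\ge C_1/n>0 .
\]
So for some $w$ the top $L'$ of the spectrum of $\cL+\eps\hat n_w$ satisfies $\eps c_1n\le L'-L_n\le\eps n$. Let $\xi'$ be a unit vector in the spectral subspace of this operator for $[L'-\eps,L']$. Then
\[
\eps\la\hat n_w\ra_{\xi'}\ge L'-\eps-L_n\ge\eps(c_1n-1),\qquad
\|(\cL-L_n)\xi'\|\le\eps+\|(L'-L_n-\eps\hat n_w)\xi'\|\le\eps(n+1).
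\]
The pair $f_w,\xi'$ has the required properties. \hfill$\Box$

\smallskip

{\it Proof of \eqref{ratio}.} Take $f$ and $\xi$ from Theorem 4, and let $\bar n=\|a(f)\xi\|^2\ge cn$. The vectors $a^*(f)\xi\in\cK_{n+1}$ and $a(f)\xi\in\cK_{n-1}$ have squared norms $\bar n+1$ and $\bar n$. By Theorem 3(b) and \eqref{virial},
\[
(\bar n+1)L_{n+1}+\bar nL_{n-1}\ge(2\bar n+1)L_n-(2n+1)\|(\cL-L_n)\xi\|-2\|\nabla f\|^2\ge(2\bar n+1)L_n-C_2 .
\]
In terms of $e_n=L_{n+1}-L_n+C_2$, this says that for all large $n$
\begin{equation}\label{slow}
e_n\ge\frac{\bar n}{\bar n+1}\,e_{n-1}.
\end{equation}

We finish with the classical Tauberian argument for slowly decreasing sequences \cite{Ha}. By \eqref{growth} the averages of $e_n$ converge to $\kappa+C_2>0$. So $e_n>0$ for some large $n$, and by \eqref{slow} for all later $n$. Let $k=\lceil n^{3/4}\log n\rceil$. Iterating \eqref{slow}, we get
\[
e_j\ge(1-Ck/n)\,e_i\qquad\text{for }n-k\le i\le j\le n+k .
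\]
Consequently,
\[
\Big(1-\frac{Ck}n\Big)\frac1k\sum_{j=n-k}^{n-1}e_j\le e_n\le\Big(1-\frac{Ck}n\Big)^{-1}\frac1k\sum_{j=n}^{n+k-1}e_j .
\]
The sums telescope, and by \eqref{growth} both averages equal $\kappa+C_2+O(\sqrt n(\log n)^2/k)$. Therefore $L_{n+1}-L_n=\kappa+O(n^{-1/4}\log n)$. In view of \eqref{Ln}, this is \eqref{ratio}, and the proof of Theorem 1 is complete. \hfill$\Box$

\smallskip

{\it Conclusion.} The ratio of successive binding energies of planar bosons with contact attraction converges to the Hammer--Son value $\exp(8\pi/\|Q\|_2^2)$. The factor $8\pi$ comes from the two-body singularity, and $\|Q\|_2^2$ comes from the mean field problem on the scale of the droplet. The second moment estimate shows that the scales in between do not change the growth rate. We do not expect our error terms to be optimal. The numerical results \cite{BP} indicate that $B_Ne^{-\kappa N}/B_2$ has a finite positive limit, and we have not proved this. Such a proof would presumably require Bogoliubov theory around the Townes soliton, with a separate treatment of its translation and dilation modes.

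\end{document}
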